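\documentclass{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}
\newtheorem{Prop}{Proposition}
\theoremstyle{definition}
\newtheorem{Def}{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\eps}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title[Deformations of the Space of Lines]
{Deformations of the Space of Lines\\ and a Conjecture of Arnold}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
The neutral metric on the space of oriented lines in $\R^3$ is conformal to
the second fundamental form of the Klein quadric in $\RP^5$, and each side of
this quadric contains a projective plane. Arnold conjectured in 1988 that this
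is typical: a domain in projective space whose connected boundary has
non-degenerate second fundamental form of signature $(k,l)$ should contain a
projective subspace of dimension $k$.

We show that the conjecture fails whenever $k,l\geq1$ and $k+l\geq3$, even for
algebraic deformations of the quadric. The examples are convex-concave, so they
also disprove the conjecture of Khovanskii and Novikov in all these signatures.
For large $l$ they contain no line at all. Further counterexamples are built
from null hypersurfaces of the neutral metric and, in the 3-sphere, from a
trefoil knot. The case of surfaces in $\RP^3$ remains open.
\end{abstract}

\maketitle

\section{Introduction}

An oriented line in $\R^3$ is determined by its direction $u$ and its moment
$m$, which satisfy $\langle u,m\rangle=0$. The space $\T$ of such lines is
thereby immersed in the Klein quadric in $\RP^5$. Guilfoyle and Klingenberg
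\cite{gk} studied a K\"ahler metric $\G$ of neutral signature on $\T$, and this
metric is conformal to the second fundamental form of the quadric. The two
sides of the quadric contain the planes $m=u$ and $m=-u$.

Much of the interest in $\G$ has come from the question of what a pointwise
condition on a second fundamental form can force globally. The best known
instance is the Carath\'eodory conjecture, to which Alp\"oge has announced a
smooth counterexample (see \cite{au}). Here we put the question to the quadric
itself. If it is deformed so that its second fundamental form stays neutral,
must each side still contain a plane?

This is a case of a conjecture of Arnold. Say that a compact domain in
$\RP^{k+l+1}$ has {\it type} $(k,l)$ if its boundary is smooth and connected,
and is concave in $k$ principal directions and convex in the other $l$ at every
point. The model is
\[
D_0=\{[a:w]\;:\;a\in\R^{k+1},\ w\in\R^{l+1},\ |w|\leq|a|\}.
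\]
The closure of the complement of such a domain has type $(l,k)$. Arnold
\cite{arn} conjectured that {\it every domain of type $(k,l)$ contains a
projective subspace of dimension $k$}, and hence that its boundary separates a
$k$-plane from an $l$-plane. This is true when $k$ or $l$ is zero, as the
boundary is then convex.

Khovanskii and Novikov \cite{kn1} isolated the class of {\it convex-concave}
sets. These are swept out by convex bodies which depend concavely on a point of
$\RP^k$, and they put forward the same conjecture for this class. They showed
that it is invariant under a duality exchanging $k$ and $l$, and they proved it
for $k=l=1$ \cite{kn2}: a convex-concave set in $\RP^3$ contains a line. They
also treated versions for non-compact hypersurfaces in affine space \cite{kn3},
one of which is true and one false.

The lines tangent to a round sphere form a null hypersurface of $\G$, and the
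Klein quadric can be bent freely along such hypersurfaces. This gives a first
answer to the question:

\vspace{0.1in}
\noindent{\bf Theorem 1.}
{\it
Every smooth simple closed curve in the open unit disc determines an
$SO(3)$-invariant domain of type $(2,2)$ in $\RP^5$ which contains no plane.
}
\vspace{0.1in}

\noindent When the curve is a circle about the origin, the boundary is one of
Cartan's isoparametric hypersurfaces \cite{cartan}. Thus a classical example
already contradicts the conjecture as it is stated, although we have not seen
this remarked. These boundaries are not homeomorphic to the quadric, however,
and they say nothing about its deformations or about convex-concave sets. Our
main result is that the conjecture fails there too:

\vspace{0.1in}
\noindent{\bf Theorem 2.}
{\it
Let $k,l\geq1$ and $k+l\geq3$. There is a domain of type $(k,l)$ in
$\RP^{k+l+1}$ which contains no $k$-plane. It is convex-concave, its boundary
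is a non-singular real algebraic hypersurface, and it can be deformed to $D_0$
through domains of type $(k,l)$.
}
\vspace{0.1in}

\noindent Together with \cite{kn2}, this settles the conjecture of Khovanskii
and Novikov: for $k,l\geq1$ it holds if and only if $k=l=1$. The case $k=l=2$
answers the question above.

The proof produces a function of two vectors which is sublinear in each but
lies above no bilinear form. We start from a seminorm of their tensor product,
add a term that is linear along the directions in which the seminorm is
degenerate, and restore convexity at a small cost. This scheme is borrowed from
\v{S}ver\'ak's example of a rank-one convex function that is not quasiconvex
\cite{sverak}. In $\RP^4$ the function is given by an explicit formula.

One might hope that a domain of type $(k,l)$ with $k$ large at least contains
subspaces of some smaller dimension. This is also false:

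\vspace{0.1in}
\noindent{\bf Theorem 3.}
{\it
If $k\geq1$ and $l\geq k(k+3)/2$, the domain of Theorem 2 can be chosen to
contain no projective line.
}
\vspace{0.1in}

We do not settle Arnold's conjecture for surfaces in $\RP^3$, which is now the
only open signature. We do show that its analogue on the double cover fails:

\vspace{0.1in}
\noindent{\bf Theorem 4.}
{\it
There is a knotted solid torus in $S^3$ whose boundary has indefinite second
fundamental form at every point and which contains no great circle.
}
\vspace{0.1in}

Section 2 relates $\G$ to the Klein quadric and proves Theorem 1. Section 3
translates convex-concave domains into functions of two vectors. Theorem 2 is
proved in section 4 and Theorem 3 in section 5, while the last section deals
with the 3-sphere.

\section{The Neutral Metric on the Klein Quadric}

Let $D\subset\RP^n$ be a compact domain with smooth boundary. In an affine
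chart near a boundary point write $D=\{F\leq0\}$ with $dF\neq0$. The {\it
second fundamental form} of $\partial D$ is the restriction of the Hessian of
$F$ to $\ker dF$. Up to a positive factor it depends neither on $F$ nor on the
chart. The domain has {\it type} $(k,l)$, where $k+l=n-1$, if $\partial D$ is
connected and this form has $k$ negative and $l$ positive eigenvalues
everywhere. Domains are always closed, and a $k$-plane is a projective subspace
of dimension $k$.

The oriented line through $x\in\R^3$ with unit direction $u$ has moment
$m=x\times u$. The map $(u,m)\mapsto[u:m]$ is a local diffeomorphism from $\T$
to the Klein quadric $\langle u,m\rangle=0$. A tangent vector to $\T$ is an
orthogonal Jacobi field $X_1+rX_2$ along the line, and by \cite[Section 3]{gk}
its squared length with respect to $\G$ is
$\langle X_1\times X_2,u\rangle$.

\begin{Prop}\label{p:klein}
We have $\G=-\langle du,dm\rangle$, so that $\G$ is proportional to the second
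fundamental form of the Klein quadric. The lines at a fixed distance from the
origin form a null hypersurface, provided that distance is positive.
\end{Prop}

\begin{proof}
For a family of lines, $X_2=\dot u$ and $X_1$ is the part of $\dot x$
orthogonal to $u$. Hence
\[
\langle\dot u,\dot m\rangle=\langle\dot u,\dot x\times u\rangle
=-\langle X_1\times X_2,u\rangle .
\]
The Hessian of $\langle u,m\rangle$ is $2\langle du,dm\rangle$, which proves
the first claim.

The distance of the line from the origin is $|m|$. Rotate so that $u=e_1$ and
$m=|m|e_2$. Then $du_1=0$, the forms $du_2,du_3,dm_2,dm_3$ are a coframe on
$\T$, and
\[
\G=-(du_2\,dm_2+du_3\,dm_3),\qquad d|m|=dm_2 .
\]
Thus $d|m|$ is a null covector.
\end{proof}

The second statement is a special case of a property of tangent hypersurfaces
studied in \cite{gg}. Its use to us is that adding a multiple of the square of
a null covector does not alter the signature of a metric. The same mechanism
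makes the second fundamental form of every Hopf torus in $S^3$ indefinite
\cite{pinkall}.

Define a map from $\RP^5$ onto the closed unit disc by
\[
\pi[u:m]=\frac{\left(|u|^2-|m|^2,\;2\langle u,m\rangle\right)}{|u|^2+|m|^2}.
\]
A point is sent to the unit circle exactly when $u$ and $m$ are linearly
dependent. Over the open disc $\pi$ is a submersion whose fibres are orbits of
$SO(3)$, and the Klein quadric is the preimage of a diameter.

\begin{Thm}
Let $\gamma$ be a smooth simple closed curve in the open unit disc, and let
$\Omega$ be the closed region that it bounds. Then $\pi^{-1}(\Omega)$ is an
$SO(3)$-invariant domain of type $(2,2)$ which contains no plane.
\end{Thm}

\begin{proof}
The boundary $\pi^{-1}(\gamma)$ is smooth and connected. The group $GL(2,\R)$
acts on $\RP^5$ by taking linear combinations of $u$ and $m$. It induces the
isometries of the Klein model of the hyperbolic plane on the disc, and so it is
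transitive on pairs consisting of a point and a tangent line. We may therefore
compute at $(u,m)=(e_1,e_2)$ and suppose that near this point the boundary has
the equation
\[
\langle u,m\rangle-|u|^2f\left(|m|^2/|u|^2\right)=0,\qquad f(1)=f'(1)=0 .
\]
In the chart $u_1=1$ the tangent space is $dm_1+du_2=0$, and the second
fundamental form is, up to sign,
\[
2(du_2\,dm_2+du_3\,dm_3)-4f''(1)\,dm_2^2 .
\]
This is neutral whatever the value of $f''(1)$.

A 3-dimensional subspace of $\R^3\oplus\R^3$ either contains a non-zero vector
with $u=0$, or is the graph $m=Au$ of an endomorphism of $\R^3$, which has a
real eigenvector. In both cases the corresponding plane contains a point that
$\pi$ maps to the unit circle. It is therefore not contained in
$\pi^{-1}(\Omega)$.
\end{proof}

The hypersurface $\pi^{-1}(\gamma)$ fibres over a circle, so its fundamental
group is infinite, whereas that of the Klein quadric has order two. From now on
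we work with deformations of the quadric.

\section{Convex-Concave Domains}

Let $V$ and $W$ be Euclidean spaces of dimensions $k+1\geq2$ and $l+1\geq2$,
with unit spheres $S(V)$ and $S(W)$.

\begin{Def}
A continuous function $h:V\times W\rightarrow\R$ is {\it bisublinear} if it is
convex and positively homogeneous of degree one in each variable separately,
and $h(-a,-b)=h(a,b)$. It is {\it strict} if, for non-zero $a$ and $b$, it is
smooth and the Hessians $h_{aa}$ and $h_{bb}$ are positive definite on
$a^\perp$ and $b^\perp$ respectively.
\end{Def}

Such functions also occur in non-smooth analysis, as the support functions of
Ioffe's fans \cite{ioffe}. Let $K_a\subset W$ be the compact convex set with
support function $h(a,\cdot)$. Then $K_{ta}=tK_a$ for every real $t$, and we
obtain a compact set
\[
D_h=\{[a:w]\;:\;a\neq0,\ w\in K_a\}\subset{\mathbb P}(V\oplus W)=\RP^{k+l+1}.
\]
The function $|a||b|$ is strict and gives $D_0$.

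Let $L$ be the $l$-plane $a=0$. A closed set disjoint from $L$ is {\it
convex-concave} \cite{kn1} if its section by each $(l+1)$-plane containing $L$
is convex, and if its projection from each hyperplane of $L$ is the complement
of an open convex set.

\begin{Prop}\label{p:graph}
The set $D_h$ is convex-concave. The projective subspaces contained in $D_h$
are the graphs of the linear maps $A:U\rightarrow W$, defined on subspaces
$U\subset V$, for which
\begin{equation}\label{e:minor}
\langle Aa,b\rangle\leq h(a,b)\qquad\mbox{for all }a\in U,\ b\in W .
\end{equation}
\end{Prop}

\begin{proof}
The sections are the sets $K_a$. Projection from the hyperplane $b^\perp$ of
$L$ takes $[a:w]$ to $[a:\langle w,b\rangle]$. The image of $D_h$ is given by
$-h(-a,b)\leq s\leq h(a,b)$, so its complement is the projectivization of the
open convex cone $s>h(a,b)$. A subspace contained in $D_h$ misses $L$ and is
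therefore a graph, and (\ref{e:minor}) says that $Aa\in K_a$.
\end{proof}

\begin{Prop}\label{p:type}
If $h$ is strict, then $D_h$ is a domain of type $(k,l)$ which can be deformed
to $D_0$ through domains of type $(k,l)$.
\end{Prop}

\begin{proof}
For $a\neq0$ the body $K_a$ has smooth boundary of positive curvature, and the
gradient $b\mapsto h_b(a,b)$ inverts its Gauss map. Hence
\[
X(a,b)=\left(a,\,h_b(a,b)\right)
\]
induces an embedding of the connected manifold $(S(V)\times S(W))/\pm1$ onto
$\partial D_h$.

By Euler's identities, the vector $\nu=(-h_a,b)$ is orthogonal to $X$ and to
its derivatives. It points outwards, since its product with $(0,b)$ is
positive. On the tangent vector $(\dot a,\dot b)$ the second fundamental form
is therefore a positive multiple of
\begin{align*}
\langle\dot\nu,\dot X\rangle
&=-\langle h_{aa}\dot a+h_{ab}\dot b,\dot a\rangle
+\langle\dot b,h_{ba}\dot a+h_{bb}\dot b\rangle\\
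&=-h_{aa}(\dot a,\dot a)+h_{bb}(\dot b,\dot b).
\end{align*}
This has $k$ negative and $l$ positive eigenvalues. The deformation is given by
the strict functions $(1-s)h+s|a||b|$ for $0\leq s\leq1$.
\end{proof}

\begin{Prop}\label{p:approx}
Every bisublinear function is a uniform limit on $S(V)\times S(W)$ of strict
functions $h'$ for which $\partial D_{h'}$ is a non-singular real algebraic
hypersurface.
\end{Prop}

\begin{proof}
Average $h(Ra,Sb)$ over $(R,S)\in SO(V)\times SO(W)$ against a smooth
probability density concentrated near the identity. The result is bisublinear
and close to $h$. It is smooth for non-zero $a$ and $b$, because the group acts
transitively on $S(V)\times S(W)$. Adding a small positive multiple of $|a||b|$
makes it strict.

So suppose that $h$ is strict, and write $D_h=\{F\leq0\}$, where $F$ is a
smooth even function on the unit sphere of $V\oplus W$ with $0$ as a regular
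value. Approximate $F$ in the $C^\infty$ topology by an even polynomial $F'$.
We can make $F'$ homogeneous by multiplying its terms by powers of
$|a|^2+|w|^2$. The domain $\{F'\leq0\}$ is a $C^\infty$-small perturbation of
$D_h$. Its sections are thus convex bodies of positive curvature, and their
support function $h'$ is $C^\infty$-close to $h$ on $S(V)\times S(W)$. Hence
$h'$ is strict and $D_{h'}=\{F'\leq0\}$.
\end{proof}

\section{The Counterexample}

Take $V=\C$ and $W=\C\oplus\R$, and write $b=(\beta,\rho)$. Put
\[
z=\beta\bar a-\rho a,\qquad\qquad
P(a,b)=\frac{\re(\beta a^3)}{|a|^2}-\frac{\re(z^3a^2)}{|z|^2|a|^2},
\]
where a fraction is taken to be zero when its denominator vanishes. The
expression $z$ is real bilinear in $a$ and $b$. The function $P$ is continuous,
and it is odd and positively homogeneous of degree one in each variable. For
$\eps>0$ define
\begin{equation}\label{e:h}
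h(a,b)=M|z|+P(a,b)+\eps|a|\left(|\beta|+|\rho|\right),
\qquad M=8+\frac{64}{\eps}.
\end{equation}

\begin{Prop}\label{p:explicit}
The function {\rm(\ref{e:h})} is bisublinear.
\end{Prop}

\begin{proof}
Only convexity needs proof. Recall that a function $rg(\varphi)$ in polar
coordinates on the plane, with $g$ smooth, is convex iff $g''+g\geq0$. Write
\[
a=e^{it},\qquad z=re^{i\varphi},\qquad\psi=3\varphi+2t .
\]
Then
\begin{equation}\label{e:H}
M|z|+P=r(M-\cos\psi)+\re(\beta e^{3it}).
\end{equation}

Fix $a$. For $g(\varphi)=M-\cos\psi$ we have $g''+g=M+8\cos\psi>0$, so the
first term on the right is a convex function of $z$. Since $z$ and the second
term are linear in $b$, the function $h$ is convex in $b$.

Now fix $b$, and suppose first that $|\beta|\neq|\rho|$. Then
$z=\beta e^{-it}-\rho e^{it}$ never vanishes, and (\ref{e:H}) is a smooth
function $H(t)$. Denote derivatives in $t$ by a prime and set $\mu=\varphi'$.
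The equation $z''+z=0$ reads
\[
r''+r=r\mu^2,\qquad\qquad 2r'\mu+r\mu'=0 .
\]
Since $\psi'=3\mu+2$, it follows that
\[
(re^{i\psi})''+re^{i\psi}=-e^{i\psi}\left(8r\mu^2+12r\mu+4(r-ir')\right),
\]
and so
\begin{equation}\label{e:second}
H''+H=Mr\mu^2+(8r\mu^2+12r\mu)\cos\psi
+\re\left(4e^{i\psi}(r-ir')-8\beta e^{3it}\right).
\end{equation}

We have $iz'=\beta e^{-it}+\rho e^{it}$ and also
$iz'=e^{i\varphi}(ir'-r\mu)$. Subtracting and adding $z$ gives
\[
2\rho e^{it}=-e^{i\varphi}(r-ir'+r\mu),\qquad\qquad
2\beta e^{-it}=e^{i\varphi}(r+ir'-r\mu).
\]
As $\rho$ is real, the first equation determines both $r-ir'$ and its
conjugate. Substituting the conjugate in the second, we obtain
\[
r-ir'=-2\rho e^{i(t-\varphi)}-r\mu,\qquad\qquad
\beta=-\rho e^{2i\varphi}-r\mu e^{i(\varphi+t)} .
\]
When these are put into (\ref{e:second}) the terms in $\rho$ cancel, leaving
\[
H''+H=r\mu^2(M+8\cos\psi)+8r\mu\left(\cos\psi+\cos(\varphi+4t)\right).
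\]
Therefore\[
H''+H\geq r\left((M-8)\mu^2-16|\mu|\right)\geq-\frac{64\,r}{M-8}
=-\eps r\geq-\eps\left(|\beta|+|\rho|\right).
\]
This says that $h(\cdot,b)$ is convex. The case $|\beta|=|\rho|$ follows by
continuity.
\end{proof}

\begin{Thm}
Let $k,l\geq1$ and $k+l\geq3$. There is a domain of type $(k,l)$ in
$\RP^{k+l+1}$ which contains no $k$-plane. It is convex-concave, its boundary
is a non-singular real algebraic hypersurface, and it can be deformed to $D_0$
through domains of type $(k,l)$.
\end{Thm}

\begin{proof}
Take $\eps=1/4$ in (\ref{e:h}) and consider the five pairs
\[
a_j=-e^{2\pi ij/5},\qquad b_j=(a_j^2,1),\qquad j=0,\dots,4 .
\]
At each of them $z=0$ and $P=\re a_j^5=-1$. Thus
\begin{equation}\label{e:neg}
h(a_j,b_j)=-1+2\eps<0 .
\end{equation}
On the other hand, if $B$ is a real bilinear form on $V\times W$, then
$B(e^{it},(e^{2it},1))$ is a trigonometric polynomial involving only the
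frequencies $1$ and $3$. Its sum over the vertices of a regular pentagon
vanishes, that is,
\begin{equation}\label{e:zero}
\sum_{j=0}^4B(a_j,b_j)=0 .
\end{equation}

If $l\geq2$, regard $\C$ and $\C\oplus\R$ as subspaces of $\R^{k+1}$ and
$\R^{l+1}$, and compose $h$ with the orthogonal projections onto them. If
$l=1$, then $k\geq2$, and we do the same after exchanging the two variables. In
either case we get a bisublinear function on $\R^{k+1}\times\R^{l+1}$ that is
negative at five pairs, and (\ref{e:zero}) holds at these pairs for every
bilinear form.

The approximation $h'$ of Proposition \ref{p:approx} can be chosen to be
negative at the same five pairs. By (\ref{e:zero}) no bilinear form lies below
$h'$, so $D_{h'}$ contains no $k$-plane by Proposition \ref{p:graph}. The other
assertions follow from Propositions \ref{p:graph}, \ref{p:type} and
\ref{p:approx}.
\end{proof}

\vspace{0.1in}
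\noindent{\bf Example 1.}
The conjecture does not even hold up to a constant factor. For the function
(\ref{e:h}) the section $K_{a_j}$ lies in the slab
$|\langle w,b_j\rangle+1|\leq2\eps$. Given $\Lambda\geq1$, take
$\eps<1/(6\Lambda)$ and dilate each of the five sections by the factor
$\Lambda$ about any one of its points. The enlarged sections still lie in the
half-spaces $\langle w,b_j\rangle<0$. By (\ref{e:zero}), no line in $\RP^4$
disjoint from $L$ meets all five.

\vspace{0.1in}
\noindent{\bf Example 2.}
The function (\ref{e:h}) may be viewed as a function of the rank-one matrix
$a\otimes b$. Kirchheim and Kristensen \cite{kk} proved that a positively
homogeneous rank-one convex function of degree one, defined on all matrices of
a given size, lies above a linear function. So for $\eps<1/2$ ours has no such
extension to the $2\times3$ matrices.

\section{Domains without Lines}

The function $P$ of the last section takes values on the pairs with $z=0$ that
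no bilinear form can match. We now show that in a larger space these values may
be prescribed at will.

Let $V=\R^{k+1}$ and let $W$ be the space of symmetric endomorphisms of $V$, so
that $\dim W=k(k+3)/2+1$. Let $Z=\operatorname{Hom}(V,\Lambda^2V)$, and give
$W$ and $Z$ their Hilbert-Schmidt norms. Define a bilinear map
$z:V\times W\rightarrow Z$ by
\[
z(a,b)v=a\wedge bv .
\]
Then $|z|\leq|a||b|$. For $a\neq0$ we have $z(a,b)=0$ iff $b$ is a multiple of
$a\otimes a$, and in general $z(a,c\otimes c)=(a\wedge c)\otimes c$.

\begin{Prop}\label{p:general}
Let $p$ be a smooth odd function on $S(V)$ and let $\eps>0$. There is a
bisublinear function $h$ on $V\times W$ such that
\begin{equation}\label{e:values}
h(a,\pm a\otimes a)=\pm p(a)+\eps\qquad\mbox{for all }a\in S(V).
\end{equation}
\end{Prop}

\begin{proof}
We first construct a function $P$ that is linear in $a$ whenever $b$ has rank
one. For $a\in S(V)$ put $E(a,b)=p(a)\langle ba,a\rangle$, and extend $E$ to be
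positively homogeneous of degree one in $a$. The smooth function
\[
g(a,c)=p(c)\langle a,c\rangle-E(a,c\otimes c)
\]
on $S(V)\times S(V)$ is odd in $a$ and even in $c$, and it vanishes on the
submanifold $c=\pm a$. The components of $a\wedge c$ vanish exactly on this
submanifold, and their differentials span its conormal bundle. Hadamard's lemma
and a partition of unity then give
\[
g(a,c)=\langle\Gamma(a,c),a\wedge c\rangle
\]
for a smooth map $\Gamma:S(V)\times S(V)\rightarrow\Lambda^2V$. After averaging
over changes of sign, $\Gamma$ is even in $a$ and odd in $c$.

Where the largest eigenvalue of $z^{T}z$ is simple, let $\pm c(z)$ be the
corresponding unit eigenvectors. Choose a smooth even function $\chi$ on
$Z\setminus\{0\}$, homogeneous of degree zero, which is supported in this open
set and equals $1$ on the maps of rank one. Put
\[
q(a,z)=\chi(z)\left\langle\Gamma\left(a/|a|,c(z)\right),\,z\,c(z)\right\rangle,
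\qquad q(a,0)=0 .
\]
This does not depend on the sign of $c(z)$, and it is smooth for non-zero $a$
and $z$. It is even and of degree zero in $a$, and odd and of degree one in
$z$. For unit vectors $a$ and $c$ we have $q(a,(a\wedge c)\otimes c)=g(a,c)$.
Hence the function $P(a,b)=E(a,b)+q(a,z(a,b))$, which is odd in each variable,
satisfies
\begin{equation}\label{e:linear}
P(a,\pm c\otimes c)=\pm p(c)\langle a,c\rangle
\qquad\mbox{for all }a\in V,\ c\in S(V).
\end{equation}

Now set
\[
h=M|z|+P+\eps|a||b| .
\]
This is continuous, has the required symmetry and homogeneity, and satisfies
(\ref{e:values}). It remains to prove that it is convex in each variable when
$M$ is large.

For $z\neq0$ write $\omega=z/|z|$. The Hessian of $|z|$ on a vector $\zeta\in Z$
is $|\omega\wedge\zeta|^2/|z|$. The Hessian $q_{zz}$ annihilates $\omega$ and is
homogeneous of degree $-1$ in $z$, so there is a constant $C$ with
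\begin{equation}\label{e:qzz}
|q_{zz}(\zeta,\zeta)|\leq C\,\frac{|\omega\wedge\zeta|^2}{|z|}.
\end{equation}
For $M\geq C$ the function $M|z|+q(a,z)$ is thus convex in $z$. Since $z$ and
$E$ are linear in $b$, it follows that $h$ is convex in $b$.

Next let $a$, $b$ and $\xi\perp a$ be unit vectors, and put $z=z(a,b)$ and
$\zeta=z(\xi,b)$. If $z\neq0$, then
\begin{equation}\label{e:haa}
h_{aa}(\xi,\xi)=M\frac{|\omega\wedge\zeta|^2}{|z|}+q_{zz}(\zeta,\zeta)+R+\eps,
\end{equation}
where
\[
R=E_{aa}(a,b)(\xi,\xi)+2q_{az}(a,\omega)(\xi,\zeta)
+|z|\,q_{aa}(a,\omega)(\xi,\xi).
\]
The function $R$ is continuous on the compact set ${\mathcal K}$ of all
quadruples $(a,b,\xi,\omega)$ of unit vectors with $\xi\perp a$ and
$z=|z|\omega$. When $z=0$, every $\omega$ is allowed here.

We claim that $R=0$ at each point of ${\mathcal K}$ where
$\omega\wedge\zeta=0$. Suppose first that $z\neq0$. Then $\zeta=\lambda z$ for
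some real $\lambda$, so $z(\xi-\lambda a,b)=0$ and $b$ has rank one. By
(\ref{e:linear}) the function $P(\cdot,b)$ is linear, which gives
$q_{zz}(\zeta,\zeta)+R=0$. The first term vanishes by (\ref{e:qzz}), and hence
so does $R$.

Suppose now that $z=0$. Then $b=\pm a\otimes a$, so $\zeta\neq0$ and
$\omega=\pm\zeta/|\zeta|$. Put
\[
a_s=a\cos s+\xi\sin s,\qquad\qquad\xi_s=\xi\cos s-a\sin s .
\]
We have $z(a_s,b)=\zeta\sin s$ and $z(\xi_s,b)=\zeta\cos s$. For small
$s\neq0$ of the appropriate sign, $(a_s,b,\xi_s,\omega)$ is a point of
${\mathcal K}$ of the kind just treated. Letting $s\rightarrow0$ proves the
claim.

By the claim and compactness, there is $M'>0$ such that
$M'|\omega\wedge\zeta|^2+R+\eps\geq0$ on ${\mathcal K}$. Take $M=C+M'$. Since
$|z|\leq1$, equations (\ref{e:qzz}) and (\ref{e:haa}) show that
$h_{aa}(\xi,\xi)\geq0$ wherever $z\neq0$. If $b$ has rank at least two, then
$z\neq0$ for all $a\neq0$, and so the homogeneous function $h(\cdot,b)$ is
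convex. Such $b$ are dense, and the result follows.
\end{proof}

\begin{Thm}
If $k\geq1$ and $l\geq k(k+3)/2$, the domain of Theorem 2 can be chosen to
contain no projective line.
\end{Thm}

\begin{proof}
In coordinates $x_0,\dots,x_k$ on $V$, let
\[
p=\sum_{j=0}^kx_j^{2j+5}.
\]
On a great circle of $S(V)$, parameterized by arc length, $p$ is a
trigonometric polynomial. If $x_j$ is the last coordinate that does not vanish
identically on the circle, its degree is exactly $2j+5$. The uniform distance
from $p$ to the trigonometric polynomials of degree at most three is therefore
positive on every great circle. By compactness it exceeds $2\eps$ on all of
them, for some $\eps>0$.

Apply Proposition \ref{p:general} with this $p$ and $\eps$. Embed $W$
isometrically in $\R^{l+1}$, compose $h$ with the orthogonal projection onto
$W$, and choose $h'$ as in Proposition \ref{p:approx} within $\eps$ of the
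result. Then $D_{h'}$ is convex-concave, has algebraic boundary, and can be
deformed to $D_0$ through domains of type $(k,l)$.

Suppose that it contains a line. By Proposition \ref{p:graph} this line is the
graph of a linear map $A$ on a 2-dimensional subspace $U\subset V$. Putting
$b=\pm a\otimes a$ in (\ref{e:minor}) and using (\ref{e:values}), we find that
\[
\left|\langle Aa,a\otimes a\rangle-p(a)\right|\leq2\eps
\qquad\mbox{for all }a\in S(U).
\]
But $\langle Aa,a\otimes a\rangle$ is a cubic form on $U$, which contradicts
the choice of $\eps$.
\end{proof}

\section{Saddle Tori in the 3-Sphere}

Regard $S^3$ as the space of rays in $\C^2$, with coordinates $(x,y)$. We look
for a solid torus that is invariant under the circle action
$(x,y)\mapsto(e^{2it}x,e^{3it}y)$.

\begin{Thm}
There is a knotted solid torus in $S^3$ whose boundary has indefinite second
fundamental form at every point and which contains no great circle.
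\end{Thm}

\begin{proof}
We first find a smooth $2\pi$-periodic function $\delta$ with
\begin{equation}\label{e:delta}
\delta''+\delta>0,\qquad 9\delta''+4\delta>0,\qquad\delta(\pi)<0 .
\end{equation}
The function $\delta_0=|\cos(\theta/2)|$ satisfies
$\delta_0''\geq-\delta_0/4$ as a distribution. For
$\delta_1=\delta_0+\frac1{10}+\frac15\cos\theta$ it follows that
\[
\delta_1''+\delta_1\geq\tfrac1{10},\qquad
9\delta_1''+4\delta_1\geq\tfrac74\delta_0+\tfrac25-\cos\theta\geq\tfrac25,
\qquad\delta_1(\pi)=-\tfrac1{10}.
\]
Here we have used $\cos\theta\leq\delta_0$. A sufficiently fine mollification
$\delta$ of $\delta_1$ satisfies (\ref{e:delta}).

By the first inequality, $\delta$ is the support function of a smooth convex
body $\Omega\subset\C$. By the third, $\Omega$ lies in the half-plane
$\re\zeta>0$, and so it is disjoint from $-\Omega$. The map
\[
X(t,\zeta)=(e^{2it},e^{3it}\zeta),\qquad t\in\R/2\pi{\mathbb Z},\quad
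\zeta\in\Omega,
\]
therefore embeds a solid torus $N$ in $S^3$. Its core is a trefoil knot.

Parameterize $\partial\Omega$ anticlockwise by arc length $s$, with a dot
denoting $d/ds$. Then $\im(\bar\zeta\dot\zeta)=\delta$, and the curvature is
$\kappa=1/(\delta''+\delta)$. By symmetry it is enough to compute at $t=0$.
Modulo $X$, $X_t$ and $X_s$, we have there
\[
X_{tt}\equiv(0,-5\zeta),\qquad X_{ts}\equiv(0,3i\dot\zeta),\qquad
X_{ss}\equiv(0,\ddot\zeta).
\]
Taking components along $i\dot\zeta$, we see that the second fundamental form
of $\partial N$ is a non-zero multiple of
\[
5\delta\,dt^2+6\,dt\,ds+\kappa\,ds^2 .
\]
Its determinant is $5\delta\kappa-9=-\kappa(9\delta''+4\delta)$, which is
negative.

The coordinate $x$ does not vanish on $N$, and it has even winding number along
every loop in $N$. On a great circle along which it does not vanish, its
winding number is $\pm1$. Hence $N$ contains no great circle.
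\end{proof}

This torus does not descend to an embedded surface in $\RP^3$. Its antipodal
image is obtained by replacing $\Omega$ with $i\Omega$. The second inequality
in (\ref{e:delta}), integrated against $\sin(2(\theta-\theta_0)/3)$, gives
$\delta(\theta_0)+\delta(\theta_0+3\pi/2)>0$ for every $\theta_0$. This says
that no line separates $\Omega$ from $i\Omega$, so the torus crosses its
antipodal image. Whether every embedded saddle torus in $\RP^3$ separates two
lines remains open.

\end{document}
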